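\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{ass}[defn]{Assumption}
\numberwithin{equation}{section}

\title{H\"older Continuity for Stochastic Porous Medium Equations\\ with Critical Gradient Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article treats the pathwise regularity of stochastic porous medium equations. In every dimension and for every exponent $m>1$ we prove that bounded solutions are H\"older continuous. The solutions may change sign, the coefficients need only be measurable and adapted, and the noise may contain an arbitrary bounded term as well as a gradient term of the scaling-critical size $|u|^{(m-1)/2}|\nabla u|$. The proof rests on dynamic exponential moments for the oscillation which enters a small cylinder from larger scales. Counterexamples built on a logarithmic clock show that the condition on the noise is sharp: for the noise $u\,\partial_xu\circ dW$, H\"older continuity holds when $m\le3$ and fails, for every H\"older exponent, when $m>3$.
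\end{abstract}

\section{Introduction}
The subject of this article is the stochastic porous medium equation
\begin{equation}\label{spme}
du=\Delta\bigl(|u|^{m-1}u\bigr)\,dt+\Sigma(x,u)\cdot dW,\qquad m>1,
\end{equation}
together with its variants with measurable coefficients and with noise in the gradient. In the absence of noise, bounded solutions are H\"older continuous. This goes back to Caffarelli and Friedman \cite{CF80} and to DiBenedetto and Friedman \cite{DF85}, see the monograph \cite{DB93} for the method of intrinsic scaling. We ask to what extent their theorem survives a stochastic perturbation.

Existence and uniqueness are well understood, see Barbu, Da Prato and R\"ockner \cite{BDR16}, Dareiotis, Gerencs\'er and Gess \cite{DGG19} and, for gradient noise, Fehrman and Gess \cite{FG19} as well as Dareiotis and Gess \cite{DG20}. Less is known about regularity. Dareiotis and Gess \cite{DG19} prove supremum estimates. Bruno, Gess and Weber \cite{BGW22} obtain optimal Sobolev regularity, which does not imply continuity when $d\ge2$. For noise that is linear in $u$, Gess \cite{G14} proves continuity by transforming the equation into a random PDE. For nonlinear $\Sigma$ there is no such transformation and, to the best of our knowledge, it has remained open whether solutions of \eqref{spme} in dimension $d\ge2$ are continuous at all.

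The stochastic versions of De Giorgi's theory concern uniformly parabolic equations. Debussche, de Moor and Hofmanov\'a \cite{DMH15} and Hsu, Wang and Wang \cite{HWW17} prove H\"older continuity without gradient noise, and Agresti, Sauerbrey and Veraar \cite{ASV25} allow spatially regular transport noise. These arguments subtract a stochastic convolution or compose with a stochastic flow. Dareiotis and Gerencs\'er \cite{DGe17} treat measurable gradient noise directly and obtain almost sure continuity at each fixed point. A direct approach meets the following obstacle. At every scale the reduction of the oscillation may fail. The failures are not independent, because nested cylinders share their final time, and in the degenerate case a failure also changes the shape of all later cylinders.

Our way around this has a parallel in the study of quadratic BSDEs by Frei, Mocha and Westray \cite{FMW12}. They show that exponential moments computed at time zero do not yield a bounded solution, whereas \emph{dynamic} exponential moments of sufficiently high order, which are conditional and uniform over stopping times, do. They prove sharpness by running a Brownian motion on a logarithmic clock, with a change of measure built into the example. Our proof also uses conditional exponential moments, with the logarithm of the spatial scale in the role of time, and our counterexamples adapt their clock and change of measure.

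The article makes three contributions. The first and main one is Theorem \ref{main}. Bounded solutions are H\"older continuous, with a deterministic exponent and with moment bounds, as soon as the noise is at most of size $1+|u|^{(m-1)/2}|\nabla u|$. The second is Corollary \ref{cormult}, which answers the question for \eqref{spme} with any $\Sigma$ of linear growth. The third is that the condition on the noise cannot be dropped. By Corollary \ref{corburgers}, for a Burgers flux it is necessary as well as sufficient. Above the threshold the noise destroys H\"older continuity almost surely, although the initial value is smooth.

Besides \cite{FMW12} we borrow the two alternatives of \cite{DF85,DB93} and the logarithmic estimate of Moser \cite{M64}, which was adapted to SPDEs in \cite{DGe17}. Envelopes growing like a small power of $|x|$ are familiar from nonlocal equations, see Silvestre \cite{S06}. Test functions transported along stochastic characteristics are due to Lions, Perthame and Souganidis \cite{LPS13}. Gassiat and Gess \cite{GG19} bound the slope of solutions by means of a one-dimensional diffusion, including for the integrated form of our example with $m=3$. Our counterexamples follow a similar quantity down to zero.

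In Section \ref{sec2} we describe the class of solutions, and Section \ref{sec3} contains the estimates at a single scale. The counterexamples are developed in Section \ref{sec4}. In Section \ref{sec5} we derive the dynamic exponential moments and prove the main theorem. An appendix supplies the supremum bound needed for \eqref{spme}.

\section{Porous Medium Equations and Entropy Inequalities}\label{sec2}
Let $(\Omega,\F,(\F_t),\PP)$ satisfy the usual conditions and carry a sequence $W=(W^k)$ of independent Brownian motions. We fix $d\ge1$, $m>1$, $\nu>0$ and $\Lambda\ge1$, and set
\[
\kappa:=\frac{m-1}{2},\qquad a_\delta(u):=(\delta+|u|)^\kappa,\quad\delta\in[0,1].
\]
The degenerate case is $\delta=0$. Positive $\delta$ is included in order to cover viscous approximations. We write $B_r$ for the ball of radius $r$ about the origin and $|\cdot|$ for the Euclidean norm, the $\ell^2$ norm and Lebesgue measure. The equations we consider have the form
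\begin{equation}\label{eq}
du=\bigl(\dv(a(u)A)+f\bigr)\,dt+G\cdot dW.
\end{equation}
Their structure is expressed through $D:=\nabla\int_0^ua(s)\,ds$, which is formally $a(u)\nabla u$. The porous medium operator corresponds to $a=a_0$ and $A=mD$.

\begin{defn}\label{defS}
Let $a\ge0$ be continuous with at most one zero, let $h\ge0$, let $\sigma\le\tau$ be bounded stopping times and let $B$ be a ball. An adapted process $u$ with continuous paths in $L^2(B)$ belongs to $\cS(a,h)$ on $[\sigma,\tau]\times B$ if the following hold on this set.
\begin{enumerate}
\item[(i)] Almost surely $u$ is bounded and $D$ is square-integrable.
\item[(ii)] There are progressively measurable $A$, $f$, $G$, valued in $\R^d$, $\R$, $\ell^2$, with
\begin{equation}\label{struct}
A\cdot D-\tfrac12|G|^2\ge\nu|D|^2-\Lambda h^2,\qquad|A|+|G|\le\Lambda(|D|+h),\qquad|f|\le\Lambda h^2.
\end{equation}
\item[(iii)] For every convex $\eta\in C^2(\R)$ and every nonnegative $\varphi\in C_c^\infty(B)$,
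\begin{multline}\label{ent}
d\int\eta(u)\varphi\,dx\le\int\Bigl[\eta'(u)\bigl(f\varphi-a(u)A\cdot\nabla\varphi\bigr)-\eta''(u)\bigl(A\cdot D-\tfrac12|G|^2\bigr)\varphi\Bigr]dx\,dt\\+\Bigl(\int\eta'(u)\varphi\,G\,dx\Bigr)\cdot dW,
\end{multline}
meaning that the right side minus the left side is a nondecreasing process.
\end{enumerate}
\end{defn}

\begin{rmk}\label{rmkex}
For a bounded weak solution of \eqref{eq} in $L^2_tH^1_x$, It\^o's formula gives \eqref{ent} with equality, see Krylov \cite{Kr13}. Condition \eqref{struct} admits the drift $\dv(\mathsf A\nabla(|u|^{m-1}u))$ for any bounded, uniformly elliptic and progressively measurable matrix $\mathsf A$. It admits any locally bounded $\Sigma$, whose size enters only through $h$. It also admits the Stratonovich noise $\sum_k\dv F^k(x,u)\circ dW^k$, of any intensity, if $|\partial_uF|\le C|u|^\kappa$ and $\dv_xF$ is bounded. Indeed, the It\^o correction then cancels the part of $\frac12|G|^2$ which is quadratic in $\nabla u$.
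\end{rmk}

A statement such as ``$u\le k$ on $I\times B$'' is understood for every $t\in I$ and almost every $x\in B$. By continuity in $L^2$, the times at which $u_t\le k$ on $B$ form a closed set. Hence the first time of violation is a stopping time, and a bound which holds initially still holds at that time. We also note that if $\chi$ is Lipschitz and piecewise $C^1$, and $a$ is bounded away from zero on the support of $\chi'$, then $\nabla\chi(u)=\chi'(u)D/a(u)$.

\begin{lem}\label{scaling}
Let $u\in\cS(a,h)$, $c\in\R$, $\omega\ne0$ and $r,\bar a>0$, and put $s:=r^2/\bar a^2$. Then
\[
v(t,x):=\frac{u(t_0+st,x_0+rx)-c}{\omega}\quad\text{belongs to}\quad\cS\Bigl(\frac{a(c+\omega\,\cdot\,)}{\bar a},\ \frac{h\sqrt s}{|\omega|\wedge1}\Bigr)
\]
on the rescaled cylinder, with the same $\nu$ and $\Lambda$.
\end{lem}
\begin{proof}
After rescaling the filtration and $W$, the processes $D$, $A$ and $G$ are multiplied by $\sqrt s/\omega$, and $f$ is multiplied by $s/\omega$.
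\end{proof}
Thus the part of $G$ which is proportional to $|D|$ does not become small at small scales. This is the sense in which it is critical.

\section{Level Set Estimates at Stopping Times}\label{sec3}
The estimates of this section are conditional on the past at the initial time, and their constants do not depend on that past. The letter $C$ denotes constants depending on $d,m,\nu,\Lambda$ and on the parameters named in the statement.

\subsection{A Conditional De Giorgi Lemma}
\begin{ass}\label{assz}
The process $z$ belongs to $\cS(a,1)$ on $[\sigma,\tau]\times B_1$. There are constants $\Gamma\ge1$ and $s_0\in\R$ such that $z\le\Gamma$ and $a(z)\le\Gamma$ on $\{z>0\}$, and
\[
a(s)\ge\Gamma^{-1}\min\{1,|s-s_0|\}^\kappa\quad\text{for }s\in[0,1].
\]
\end{ass}

\begin{lem}\label{DG}
Let Assumption \ref{assz} hold, let $\theta\in(0,\frac12]$, $0\le k\le1-\theta$ and $2\theta\le\rho\le1$, and let $V$ be the measure of $\{z>k\}\cap([\sigma,\tau]\times B_\rho)$. For every $\vartheta>0$, outside an event of $\F_\sigma$-conditional probability at most $C(\Gamma,\theta)\,\vartheta^{2/(d+2)}$,
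\[
V\le\vartheta\quad\text{implies}\quad z\le k+\theta\ \text{ on }(\sigma+\theta,\tau]\times B_{\rho-\theta}.
\]
If $z_\sigma\le k$ on $B_\rho$, then $(\sigma+\theta,\tau]$ may be replaced by $[\sigma,\tau]$.
\end{lem}
\begin{proof}
Put $\theta_n:=\theta(1-2^{-n})$, $k_n:=k+\theta_n$, $\rho_n:=\rho-\theta_n$ and $\sigma_n:=\sigma+\theta_n$. Let $V_n(t)$ be the measure of $\{z>k_n\}\cap([\sigma_n,t]\times B_{\rho_n})$. Choose $\zeta\in C_c^\infty(B_{\rho_n})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{\rho_{n+1}}$ and $|\nabla\zeta|\le C2^n$. Let $\xi_t$ increase linearly from $0$ at $\sigma_n$ to $1$ at $\sigma_{n+1}$ and be constant otherwise. For the last assertion take $\sigma_n:=\sigma$ and $\xi:=1$ instead.

We use \eqref{ent} with $\eta(z)=(z-k_n)_+^3$ and $\varphi=\zeta^2$, and multiply by $\xi$. By \eqref{struct} and Young's inequality,
\begin{equation}\label{energy}
E_t:=\xi_t\int(z_t-k_n)_+^3\zeta^2\,dx+3\nu\int_\sigma^t\!\xi\int(z-k_n)_+|D|^2\zeta^2\,dx\,ds\le C4^nV_n(t)+\mathcal M_t,
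\end{equation}
where $\mathcal M$ is a continuous local martingale with $\mathcal M_\sigma=0$. Fix $\eps\in(0,1)$ and $\vartheta_n>0$. Until $V_n$ exceeds $\vartheta_n$, the process $C4^n\vartheta_n+\mathcal M$ is a nonnegative local martingale which dominates $E$. By the maximal inequality, outside an event of conditional probability at most $\eps2^{-n-1}$,
\begin{equation}\label{ville}
V_n(\tau)\le\vartheta_n\quad\text{implies}\quad\sup_tE_t\le2C8^n\vartheta_n/\eps.
\end{equation}

Divide $[k_n,k_{n+1}]$ into five intervals of equal length $l$. Either the second or the fifth, call it $I$, has distance at least $l$ from $s_0$. On $I$ we have $a\ge\Gamma^{-1}l^\kappa$ and $z-k_n\ge l$. Let $\chi$ increase linearly from $0$ to $1$ across $I$ and be constant on either side. Then
\[
\chi(z)^2\le l^{-3}(z-k_n)_+^3,\qquad|\nabla\chi(z)|^2\le\Gamma^2l^{-3-2\kappa}(z-k_n)_+|D|^2.
\]
Let $g:=\chi(z)\zeta$ on the time interval $[\sigma_{n+1},\tau]$. If $V_n(\tau)\le\vartheta_n$, then by \eqref{ville} both $\sup_t\int g^2$ and $\iint|\nabla g|^2$ are at most $C^{n+1}\vartheta_n/\eps$. Moreover $g=1$ on the set measured by $V_{n+1}(\tau)$. The Gagliardo--Nirenberg inequality therefore gives, for a constant $C_*\ge2$,
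\[
V_{n+1}(\tau)\le\iint g^{2+4/d}\le C\Bigl(\sup_t\int g^2\Bigr)^{2/d}\iint|\nabla g|^2\le\bigl(C_*^{n+1}\vartheta_n/\eps\bigr)^{1+2/d}.
\]
Take $\vartheta_n:=\vartheta C_*^{-n(d+2)/2}$ and $\eps:=C_*^{1+d/2}\vartheta^{2/(d+2)}$, noting that there is nothing to prove if $\eps\ge1$. The right side then equals $\vartheta_{n+1}$. Outside an event of conditional probability at most $\eps$, the bound $V\le\vartheta$ thus implies $V_n(\tau)\to0$. The claim follows by continuity in $L^2$.
\end{proof}

The power of $\vartheta$ in Lemma \ref{DG} is too small for our purposes. Since the lemma holds from every stopping time, it improves itself. The argument is the one behind the John--Nirenberg inequality for BMO martingales, see Kazamaki \cite{Ka94}.

\begin{lem}\label{JN}
Let Assumption \ref{assz} hold with $\tau-\sigma\le\vartheta$ and $z_\sigma\le0$ on $B_1$. For every $q>0$, the bound $z\le1$ on $[\sigma,\tau]\times B_{1/2}$ fails with $\F_\sigma$-conditional probability at most $C(\Gamma,q)\,\vartheta^q$.
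\end{lem}
\begin{proof}
We may assume $\vartheta\le1$. Choose an integer $n\ge q(d+2)/2$ and set $\theta:=1/(2n)$. Let $\sigma_0:=\sigma$. For $1\le i\le n$ let $\sigma_i$ be the first time at which the bound $z\le i\theta$ on $B_{1-i\theta}$ is violated, capped at $\tau$. These times increase with $i$, and the $i$th bound holds at $\sigma_i$. The last assertion of Lemma \ref{DG}, applied from $\sigma_i$ with $V\le|B_1|\vartheta$, gives
\[
\PP(\sigma_{i+1}<\tau\,|\,\F_{\sigma_i})\le C\vartheta^{2/(d+2)}\,\mathbf 1_{\{\sigma_i<\tau\}}.
\]
Hence $\PP(\sigma_n<\tau\,|\,\F_\sigma)\le C^n\vartheta^q$, and on $\{\sigma_n=\tau\}$ the asserted bound holds.
\end{proof}

\subsection{Reduction of the Oscillation}
\begin{lem}\label{reduce}
For every $\eps>0$ there is $\gamma\in(0,\frac14]$ with the following property. Let $t_1\in[\frac12,1]$ and let $v\in\cS(a,\gamma)$ on $[0,\tau]\times B_1$ satisfy $|v|\le1$. Suppose that $a\le2^\kappa$ on $[-1,1]$ and $a(s)\ge s^\kappa$ on $[0,1]$. Then with $\F_0$-conditional probability at least $1-\eps$, either $\tau<t_1$, or $v_{t_1}\le1-\gamma$ on $B_{1/4}$, or $v_{t_1}\ge-1+\gamma$ on $B_{1/4}$.
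\end{lem}
\begin{proof}
We may assume $\tau\le t_1$. For $\theta\in(0,\frac14]$ let
\[
\sigma:=\tau\wedge\inf\Bigl\{t\ \Big|\ \int_{B_1}(\tfrac12-v_t)_+\,dx\ge\theta\Bigr\}.
\]
We distinguish two cases within the event $\{\tau=t_1\}$.

If $\sigma>t_1-\theta$, then $\{v<\frac14\}$ has measure at most $(4+|B_1|)\theta$ in $[0,t_1]\times B_1$. By Lemma \ref{scaling}, $z:=1-4v$ satisfies Assumption \ref{assz} on $[0,\tau]$ with $s_0=1$. Lemma \ref{DG} with $k=0$, $\rho=1$ and gap $\frac14$ gives $v_{t_1}\ge0$ on $B_{3/4}$, outside an event of probability $C\theta^{2/(d+2)}$. We fix $\theta$ so that this is at most $\eps/3$. From now on constants may depend on $\theta$ and $\eps$, but not on $\gamma$.

If $\sigma\le t_1-\theta$, then $|\{v_\sigma<\frac12\}\cap B_1|\ge2\theta/3$. Put $\ell:=\log(1/\gamma)$ and, for $v\le1$,
\[
\eta(v):=-\log\bigl(1-(1-\gamma)(2v-1)_+^3\bigr).
\]
This function vanishes for $v\le\frac12$ and satisfies $0\le\eta\le\ell$, $0\le\eta'\le6/\gamma$ and $(\eta')^2\le\eta''\le60/\gamma^2$. Choose $\rho\in[\frac12,1)$ with $|B_1\setminus B_\rho|\le\theta/6$, and $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_\rho$. Set
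\[
Y_t:=\int\eta(v_t)\zeta^2\,dx,\qquad I_t:=\int\eta'(v_t)^2|D_t|^2\zeta^2\,dx,
\]
so that $Y_\sigma\le\ell(|B_\rho|-\theta/2)$. From \eqref{ent} and \eqref{struct} with $h=\gamma$ we obtain
\[
dY\le\bigl(C-\tfrac\nu2I\bigr)\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C(I+1)\,dt,\qquad\mathcal M_\sigma=0.
\]
For $c>0$, the maximal inequality for the stochastic exponential of $2c\mathcal M$ shows that $\mathcal M\le c\langle\mathcal M\rangle+(2c)^{-1}\log(3/\eps)$ at all times, outside an event of probability $\eps/3$. With $c$ small this yields
\[
Y_t+\frac\nu4\int_\sigma^tI_s\,ds\le\ell\bigl(|B_\rho|-\theta/2\bigr)+C,\qquad\sigma\le t\le\tau.
\]
Let $\theta':=\theta/(6|B_1|)$. For large $\ell$, the mean of $\eta(v_t)$ over $B_\rho$ is therefore at most $(1-2\theta')\ell$. Since $a\ge2^{-\kappa}$ where $\eta'\neq0$, we also have $\int_\sigma^\tau\int_{B_\rho}|\nabla\eta(v)|^2\le C\ell$. By the inequalities of Poincar\'e and Chebyshev, $\{\eta(v)>(1-\theta')\ell\}$ has measure at most $C/\ell$ in $[\sigma,\tau]\times B_\rho$.

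This set contains $\{v>1-\gamma'\}$, where $\gamma':=(\gamma^{1-\theta'}-\gamma)/6$. For small $\gamma$ we have $2\gamma\le\gamma'\le\frac14$. Then $z:=(v-1+\gamma')/\gamma'$ satisfies Assumption \ref{assz} on $[\sigma,\tau]$ with $\Gamma=2^\kappa$. Lemma \ref{DG} with $k=0$, gap $\theta/2$ and $\vartheta=C/\ell$ gives $z_{t_1}\le\frac12$ on $B_{1/4}$, and hence $v_{t_1}\le1-\gamma$ there. The exceptional event has probability at most $\eps/3$ once $\gamma$ is small enough.
\end{proof}

\section{Counterexamples to the H\"older Continuity of Solutions}\label{sec4}
Before combining these estimates we show what happens when \eqref{struct} is violated. In this section $W$ is a single Brownian motion, and on $\TT:=\R/2\pi\mathbb Z$ we consider
\begin{equation}\label{burgers}
du=\partial_x^2\bigl(|u|^{m-1}u\bigr)\,dt+u\,\partial_xu\circ dW,\qquad u_0(x)=\sin x.
\end{equation}
For $\delta\in(0,1]$ let $b(v):=m|v|^{m-1}+\delta^{m-1}$. The viscous approximation reads, in It\^o form,
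\begin{equation}\label{viscous}
du^\delta=\partial_x\Bigl(\bigl(b(u^\delta)+\tfrac12(u^\delta)^2\bigr)\partial_xu^\delta\Bigr)dt+u^\delta\partial_xu^\delta\,dW,\qquad u^\delta_0(x)=\sin x.
\end{equation}
Modify the flux $u^2/2$ outside $[-1,1]$ so that it is even and has bounded derivatives. From the existence, uniqueness and stability theory of \cite{DG20} we take the following facts. Equation \eqref{viscous} has a unique solution in $C_tL^2_x\cap L^2_tH^1_x$, and as $\delta\downarrow0$ it converges in $L^1(\Omega\times[0,T]\times\TT)$, for every $T$, to the entropy solution $u$ of \eqref{burgers}.

In It\^o's formula for $\int\eta(u^\delta)\,dx$ the terms due to the noise cancel. A convex $\eta$ which vanishes exactly on $[-1,1]$ thus gives $|u^\delta|\le1$, so the modification of the flux is immaterial. By uniqueness $u^\delta$ is odd, hence it vanishes at $0$ and $\pi$. The same argument on $(0,\pi)$ then shows that $u^\delta\ge0$ there.

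We write $[u]_{\beta,Q}$ for the $\beta$-H\"older seminorm in $(t,x)$ of the continuous version of $u$ on $Q$, and set it to $+\infty$ if there is no such version.

\subsection{A Barrier on the Logarithmic Clock}
Without the diffusion, $x/L_t$ solves the equation in \eqref{burgers} when $L:=2-W$. This profile becomes a jump at $\tau_*:=\inf\{t\,|\,L_t=0\}$. At height $\omega$ the diffusion erodes it at the relative rate $\omega^{m-3}/L^2$. The natural clock is therefore
\[
\Theta_t:=\int_0^t\frac{ds}{L_s^2},\qquad t<\tau_*.
\]
It takes the place of the clock $\int dt/(T-t)$ in \cite{FMW12}.

\begin{lem}\label{barrier}
Let $m\ge3$, $N\ge1$ and $M\ge3$, and let $\omega$ solve
\[
d\omega_t=-(m+1)N\omega_t^{m-2}\,d\Theta_t,\qquad\omega_0=1/(2M).
\]
Almost surely, $u_t(x)\ge\frac12\omega_tL_t^{1/N}$ for almost all $(t,x)$ such that $t<\tau_*$, $\sup_{s\le t}L_s<M$, $L_t<\frac16$ and $2L_t<x<3L_t$.
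\end{lem}
\begin{proof}
We fix $\delta$, write $u$ for $u^\delta$, and work until $L$ leaves a compact subinterval of $(0,M)$. In particular $\omega L\le\frac12$. For $v\ge0$ put $y:=x-vL_t$ and
\[
g(t,x,v):=\log y+N\log(1-y)-N\log\frac{v+\delta}{\omega_t}\qquad\text{if }0<y<1,
\]
with $g:=-\infty$ otherwise. Let $\phi:=\Xi(g)$, where $\Xi$ is smooth, nondecreasing, and positive exactly on $(0,\infty)$. Where $g>0$ we have $v+\delta<\omega(1-y)$ and $\delta^N<x<\frac32$. Thus $\phi$ is a smooth function of $(x,v,L,\omega)$ which vanishes for $x$ near $0$ and $\pi$. Define
\[
E_t:=\int_0^\pi\!\int_{u_t(x)}^\infty\phi(t,x,v)\,dv\,dx.
\]
At time zero, $\phi>0$ forces $v<x/2\le\sin x$, so $E_0=0$. We show that $E$ is nonincreasing.

We apply It\^o's formula, which is justified by mollifying $u$ in $x$. Below, subscripts denote partial derivatives, and $\phi$, $b$ are evaluated at $v=u$ unless they appear under $\int dv$. Since $\phi_L=-v\phi_x$ and $dL=-dW$, the coefficient of $dW$ is the integral in $x$ of
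\[
-u\phi u_x+\int_u^\infty v\phi_x\,dv=\frac{d}{dx}\int_u^\infty v\phi\,dv.
\]
The second order terms, together with the drift $\frac12\partial_x(u^2u_x)$, give the integral of
\[
-\frac12u^2\phi_xu_x+\frac12\int_u^\infty v^2\phi_{xx}\,dv=\frac12\,\frac{d}{dx}\int_u^\infty v^2\phi_x\,dv.
\]
Both integrals vanish, and we are left with
\begin{equation}\label{dE}
\frac{dE}{dt}=\int_0^\pi\!\int_u^\infty\Xi'(g)\frac{N\dot\omega}{\omega}\,dv\,dx+\int_0^\pi b\,\bigl(\phi_vu_x^2+\phi_xu_x\bigr)\,dx.
\end{equation}

Put $P:=g_x=1/y-N/(1-y)$, $Q:=N/(v+\delta)$ and $R:=-g_v=LP+Q$. On the support of $\phi$ we have $Q\ge2LN/(1-y)$, and therefore
\begin{equation}\label{Rbound}
R\ge L\Bigl(\frac1y+\frac{N}{1-y}\Bigr),\qquad|g_{xx}|=\frac1{y^2}+\frac{N}{(1-y)^2}\le\frac{R^2}{L^2}.
\end{equation}
In particular $\phi_v\le0$. With $s:=P/R$ we have $\phi_x=-s\phi_v$, so that
\[
\phi_vu_x^2+\phi_xu_x=\phi_v(u_x-s)^2-\phi_xu_x+s\phi_x\le-\phi_xu_x+s\phi_x.
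\]
Integrating $\frac{d}{dx}\int_u^\infty b\phi_x\,dv$ over $(0,\pi)$, and writing $bs\phi_x=-\int_u^\infty(bs\phi_x)_v\,dv$, we bound the last term of \eqref{dE} by
\[
-\int_0^\pi\!\int_u^\infty\bigl[b\phi_{xx}+(bs\phi_x)_v\bigr]dv\,dx=-\int_0^\pi\!\int_u^\infty\Xi'(g)\Bigl[bg_{xx}+\Bigl(\frac{bP^2}{R}\Bigr)_v\Bigr]dv\,dx.
\]
Here the two terms containing $\Xi''$ have cancelled. We have $P_v=-Lg_{xx}$, $Q_v=-Q^2/N$ and $b'\ge0$. Together with \eqref{Rbound} and $m\ge3$ this gives
\[
bg_{xx}+\Bigl(\frac{bP^2}{R}\Bigr)_v=\frac{bQ^2}{R^2}\Bigl(g_{xx}+\frac{P^2}{N}\Bigr)+\frac{b'P^2}{R}\ge-\frac{bQ^2}{L^2}\ge-\frac{(m+1)N^2\omega^{m-3}}{L^2}=\frac{N\dot\omega}{\omega}.
\]
Hence $dE/dt\le0$ and $E\equiv0$.

It follows that $g(t,x,u_t(x))\le0$ for almost every $x\in(0,\pi)$. If $L<\frac16$ and $2L<x<3L$, then $y=x-uL$ lies in $[L,\frac12]$, and we obtain $u+\delta\ge\frac12\omega L^{1/N}$. Since $\omega$ does not depend on $\delta$, we can let $\delta\downarrow0$.
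\end{proof}

\subsection{Loss of H\"older Continuity under Supercritical Noise}
\begin{prop}\label{super}
Let $m>3$. Almost surely, the solution of \eqref{burgers} satisfies $[u]_{\beta,Q}=+\infty$ for every $\beta>0$ and every neighbourhood $Q$ of $(\tau_*,0)$.
\end{prop}
\begin{proof}
By It\^o's formula,
\begin{equation}\label{logL}
\log L_t=\log2+\int_0^t\frac{dL_s}{L_s}-\frac12\Theta_t,
\end{equation}
and the stochastic integral has quadratic variation $\Theta$. As $t\uparrow\tau_*$ the left side diverges, so $\Theta_t\to\infty$. The law of large numbers for Brownian motion then gives $\Theta_t\sim2\log(1/L_t)$.

Apply Lemma \ref{barrier} simultaneously for all integers $N$ and $M$, and choose $M>\sup_{t\le\tau_*}L_t$. Since $\omega^{3-m}$ is an affine function of $\Theta$, the height $\omega_t$ decays only like a negative power of $\log(1/L_t)$. If $[u]_{\beta,Q}$ were finite, then $u_t(0)=0$ by oddness, and $\omega_tL_t^{1/N}=O(L_t^\beta)$ as $t\uparrow\tau_*$. This is impossible for $N>1/\beta$.
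\end{proof}

\subsection{Loss of Moments under Critical Noise}
For $m=3$ the height decays like a power of $L$. As in \cite{FMW12}, a change of measure with constant drift on the logarithmic clock has a polynomial cost, which a high moment can absorb.

\begin{prop}\label{crit}
Let $m=3$ and $Q=[\frac12,1]\times\TT$. For every $\beta>0$ there is $p<\infty$ such that the solution of \eqref{burgers} satisfies $\E\bigl[[u]_{\beta,Q}^p\bigr]=+\infty$.
\end{prop}
\begin{proof}
Choose $N>1/\beta$ and $K\ge16$ with $K(\beta-1/N)\ge4N+1$. We condition on the event that $1\le L\le3$ on $[0,\frac12]$, which has positive probability. Define $t(s)$ by $\Theta_{t(s)}=\Theta_{1/2}+s$. By \eqref{logL}, $\log L_{t(s)}=\log L_{1/2}+Z_s-s/2$ for a Brownian motion $Z$ independent of $\F_{1/2}$. Let
\[
\Omega_n:=\bigl\{Z_s\le\tfrac14-Ks\ \text{ for all }s\le n\bigr\},\qquad\frac{d\mathbb Q}{d\PP}:=\exp\bigl(-2KZ_n-2K^2n\bigr).
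\]
Under $\mathbb Q$ the process $Z$ has drift $-2K$, so $\mathbb Q(\Omega_n)\ge1-e^{-K/2}\ge\frac12$. The Cauchy--Schwarz inequality gives $\PP(\Omega_n)\ge\frac14e^{-4K^2n}$.

On $\Omega_n$ we have $L_{t(s)}<4e^{-Ks}$ for $s\le n$, and thus $t(n)=\frac12+\int_0^nL_{t(s)}^2\,ds\le1$. In Lemma \ref{barrier} take $M=4$, so that $\omega=\frac18e^{-4N\Theta}$. At time $t(n)$ it gives, with $c>0$ independent of $n$,
\[
[u]_{\beta,Q}\ge c\,e^{-4Nn}e^{K(\beta-1/N)n}\ge c\,e^n\qquad\text{on }\Omega_n.
\]
Letting $n\to\infty$ proves the claim for every $p>4K^2$.
\end{proof}

\section{Characterization of H\"older Continuity}\label{sec5}
We return to the class $\cS(a_\delta,H)$. Instead of nested cylinders we use disjoint time intervals, and at the end of each we record an envelope for the solution at all larger spatial scales. We first control how much this envelope can deteriorate.

\subsection{Dynamic Exponential Moments of the Inflow}
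Let $u\in\cS(a_\delta,H)$ on $[0,\tau]\times B_{1/2}$ with $|u|\le1$, and let $\alpha\in(0,1/m]$. Given a centre $c\in[-1,1]$, an amplitude $\omega\in(0,1]$ and a duration $s>0$, we define the intrinsic radius $r$ and the envelope $w_r$ by
\begin{equation}\label{radius}
\mu:=\delta+|c|+\omega,\qquad r:=\sqrt s\,\mu^\kappa,\qquad w_r(x):=\max\{1,|x|/r\}^\alpha.
\end{equation}

\begin{lem}\label{inflow}
Let $t<t'\le t+s$ and suppose that
\begin{equation}\label{small}
(2/\omega)^{1/\alpha}\,r\le\frac{(\alpha\omega)^{1+\kappa}}{2+H}.
\end{equation}
On any event in $\F_t$ on which $t\le\tau$ and $|u_t-c|\le\omega w_r$ on $B_{1/2}$, there is an $\F_{t'}$-measurable integer $X\ge0$ such that
\[
|u-c|\le\omega e^{\alpha X}w_r\ \text{ on }[t,t'\wedge\tau]\times B_{1/2},\qquad\E\bigl[e^{qX}\,\big|\,\F_t\bigr]\le C_q\ \text{ for all }q>0.
\]
The constant $C_q$ depends only on $d,m,\nu,\Lambda$ and $q$. In particular it does not depend on $\alpha$.
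\end{lem}
\begin{proof}
For an integer $j\ge0$ consider the bound
\begin{equation}\tag{$\mathrm B_j$}
|u-c|\le\omega e^{\alpha(j+2)}\quad\text{on }[t,t'\wedge\tau]\times(B_{e^jr}\cap B_{1/2}).
\end{equation}
It is trivial when $\omega e^{\alpha(j+2)}\ge2$. Let $J$ be the least integer such that $(\mathrm B_j)$ holds for all $j\ge J$. Then $X:=J+3$ has the first property. For the second it suffices to show that, for every $q$, the event that $(\mathrm B_{j+1})$ holds and $(\mathrm B_j)$ fails has conditional probability at most $C_qe^{-qj}$.

Fix $j$ with $\omega e^{\alpha(j+2)}<2$ and put $\rho:=e^{j+1}r$. By \eqref{small}, $\rho\le(\alpha\omega)^{1+\kappa}/(2+H)\le\frac12$. We treat the upper bound on $u-c$, the lower one being symmetric. Set
\[
k:=c+\omega e^{\alpha(j+1)},\qquad\Delta:=\omega e^{\alpha(j+1)}(e^\alpha-1)\ge\alpha\omega,\qquad\bar a:=\max_{[k,k+4\Delta]}a_\delta.
\]
We stop at the first violation of $(\mathrm B_{j+1})$, and rescale $z:=(u-k)/\Delta$ by Lemma \ref{scaling} with radius $\rho$ and this $\bar a$. Initially $z\le0$ on $B_1$, and up to the stopping time $z\le1+e^\alpha\le4$.

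The rescaled coefficient $a$ is at most $1$ on $[0,4]$. For $v\in[0,1]$ we have $\bar a^{1/\kappa}\le\delta+|k+\Delta v|+4\Delta$. With $s_0:=-k/\Delta$ this gives
\[
a(v)^{1/\kappa}\ge\frac{|v-s_0|}{|v-s_0|+4}\ge\frac15\min\{1,|v-s_0|\}.
\]
Since $\bar a\ge\Delta^\kappa$, the rescaled value of $h$ is $H\rho/(\bar a(\Delta\wedge1))\le H\rho/(\alpha\omega)^{1+\kappa}\le1$. Thus Assumption \ref{assz} holds with $\Gamma=\max\{4,5^\kappa\}$. Finally, $\bar a^{1/\kappa}\le5\mu e^{\alpha(j+2)}$ and $2\kappa\alpha\le1$, so the rescaled time interval has length at most
\[
s\bar a^2/\rho^2\le25^\kappa e^{2\kappa\alpha(j+2)-2j-2}\le25^\kappa e^{-j}.
\]
By Lemma \ref{JN}, $z\le1$ on $B_{1/2}$ up to the stopping time, except with conditional probability $C_qe^{-qj}$. As $\rho/2\ge e^jr$, this is the upper bound in $(\mathrm B_j)$.
\end{proof}

\subsection{H\"older Continuity under Critical Noise}
A successful step will lower the logarithm of the amplitude by a multiple of $\alpha$, and an unsuccessful one will raise it by at most $2\alpha X$. Since the moments of $X$ are conditional, they can be multiplied over the steps.

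\begin{thm}\label{main}
Let $m>1$ and $\delta\in[0,1]$, let $\tau\le T$ be a stopping time, and let $u\in\cS(a_\delta,H)$ on $[0,\tau]\times B_1$ with $|u|\le M$ there. For every $N\ge1$ there is $p_0\ge N$, depending only on $d,m,\nu,\Lambda$ and $N$, such that for all $p\ge p_0$ and $t_*>0$,
\[
\E\bigl[[u]_{N/p,\,Q}^p\bigr]\le C,\qquad Q:=[t_*,\tau]\times B_{1/2}.
\]
The constant $C$ depends in addition on $p,H,M,T$ and $t_*$, but not on $\delta$. In particular, $u$ is almost surely H\"older continuous on $Q$, with a deterministic exponent.
\end{thm}
\begin{proof}
By Lemma \ref{scaling} we may assume $M=1$. We begin by choosing the constants. Let $q:=40(N+d+2)$, and let $C_0:=C_{8q}$ be given by Lemma \ref{inflow}. Choose $K$ such that
\begin{equation}\label{Kchoice}
e^K\ge2^{\kappa+2},\qquad e^{-qK/2}+(C_0+1)e^{-qK}\le e^{-qK/4}.
\end{equation}
Let $\gamma$ be given by Lemma \ref{reduce} for $\eps=e^{-2qK}$. Put $\alpha:=q/p$ and $y:=\alpha K$. For $p$ larger than some $p_0$ we have $\alpha\le1/m$, $y\le1$ and
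\begin{equation}\label{ychoice}
e^{y/4}-y\le e^{-y/2},\qquad(1-\gamma)e^{y/4}+y\le e^{-y/2}.
\end{equation}

Fix $t^*\ge t_*$ and $x^*\in B_{1/2}$. After a translation $x^*=0$, and we work on $B_{1/2}$. For a large integer $n$ and $0\le k\le n$ set
\[
s_k:=e^{-4Kn-6Kk},\qquad t_k:=t^*-s_k.
\]
We construct $\F_{t_k}$-measurable pairs $(c_k,\omega_k)$, with $|c_k|\le1$ and $e^{-yk/2}\le\omega_k\le1$, such that
\begin{equation}\label{hyp}
|u_{t_k}-c_k|\le\omega_kw_{r_k}\ \text{ on }B_{1/2}\qquad\text{whenever }t_k\le\tau.
\end{equation}
Here $\mu_k$ and $r_k$ are obtained from $(c_k,\omega_k,s_k)$ by \eqref{radius}. The pairs will take countably many values, so we may treat them as constants after conditioning on $\F_{t_k}$. The pair $(0,1)$ always satisfies \eqref{hyp}, and we start from it.

The left side of \eqref{small} is at most $2^{1/\alpha}3^\kappa e^{-3Kn/2}$. Since $\alpha(1+\kappa)\le1$, the right side is at least $\alpha^{1+\kappa}e^{-Kn/2}/(2+H)$. Hence there is $n_0$, independent of $t^*$, $x^*$ and $\delta$, such that for $n\ge n_0$ condition \eqref{small} holds at every step, $H\sqrt{s_k}/\omega_k\le\gamma$, and $s_0<t_*$.

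Suppose that $(c,\omega)=(c_k,\omega_k)$ is given. We drop the index $k$ and use primes for the index $k+1$. On $\{t\le\tau\}$ let $X$ be given by Lemma \ref{inflow} for $[t,t']$, and let $\bar\omega:=\omega e^{y/4}$. We call the step \emph{successful} if $\tau<t'$, or if $X\le K/4$ and one of the bounds
\begin{equation}\label{gain}
u_{t'}-c\le(1-\gamma)\bar\omega\ \text{ on }B_{r/4},\qquad u_{t'}-c\ge-(1-\gamma)\bar\omega\ \text{ on }B_{r/4}
\end{equation}
holds. To estimate the probability of success, stop at the first violation of $|u-c|\le\bar\omega$ on $B_r$. On $\{X\le K/4\}$ this does not occur before $t'\wedge\tau$. Rescale $v:=\pm(u-c)/\bar\omega$, where $\pm c\ge0$, with radius $r$ and $\bar a=\mu^\kappa$. The unit of time is then $s$, and the new coefficient is $a_\delta(|c|+\bar\omega v)/\mu^\kappa$. It is at most $2^\kappa$ on $[-1,1]$ and at least $v^\kappa$ on $[0,1]$. Thus Lemma \ref{reduce} applies with $t_1=1-e^{-6K}$, and
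\begin{equation}\label{fail}
\PP(\text{no success}\,|\,\F_t)\le\PP(X>K/4\,|\,\F_t)+e^{-2qK}\le(C_0+1)e^{-2qK}.
\end{equation}

After a success we put $\omega':=\omega e^{-y/2}$. If $\tau<t'$ we keep $c$, and \eqref{hyp} is void. Otherwise let $c'$ be the projection onto $[-1,1]$ of $c-y\omega$ if the first bound in \eqref{gain} holds, and of $c+y\omega$ if only the second does. The projection does not increase the distance to $u$. On $B_{r/4}$ we get $|u_{t'}-c'|\le\omega'$ from \eqref{gain}, $|u_{t'}-c|\le\bar\omega$ and \eqref{ychoice}. Moreover $\mu'\le2\mu$, so that $4r'/r\le2^{\kappa+2}e^{-3K}\le e^{-2K}$. For $|x|\ge r/4$ this gives
\[
|u_{t'}(x)-c'|\le\omega(e^{y/4}+y)\Bigl(\frac{4|x|}{r}\Bigr)^\alpha\le\omega e^{5y/4}e^{-2y}\Bigl(\frac{|x|}{r'}\Bigr)^\alpha\le\omega'w_{r'}(x).
\]

After an unsuccessful step we put $(c',\omega'):=(c,\omega e^{2\alpha X})$ if $\omega e^{2\alpha X}\le1$, and $(c',\omega'):=(0,1)$ otherwise. In the first case $r'/r\le e^{2\kappa\alpha X}\le e^X$, so that $w_r\le e^{\alpha X}w_{r'}$. Thus \eqref{hyp} holds at time $t'$ in all cases, and the construction is complete.

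Since $p\alpha=q$, the Cauchy--Schwarz inequality, \eqref{fail} and \eqref{Kchoice} yield
\[
\E\bigl[(\omega'/\omega)^p\,\big|\,\F_t\bigr]\le e^{-qK/2}+\E\bigl[e^{2qX}\mathbf 1_{\{\text{no success}\}}\,\big|\,\F_t\bigr]\le e^{-qK/4}.
\]
Hence $\E[\omega_n^p]\le e^{-qKn/4}$. Put $\varrho_n:=s_n=e^{-10Kn}$ and note that $r_n\ge\sqrt{s_n}\,\omega_n^\kappa\ge\varrho_n$. We apply Lemma \ref{inflow} once more, on $[t_n,t^*]$. The oscillation $O_n(t^*,x^*)$ of $u$ on the part of $[t^*-\varrho_n,t^*]\times(x^*+B_{\varrho_n})$ lying before $\tau$ is then at most $2\omega_ne^{\alpha X}$. Therefore
\begin{equation}\label{osc}
\E\bigl[O_n(t^*,x^*)^p\bigr]\le2^pC_0\,e^{-qKn/4}=2^pC_0\,\varrho_n^{N+d+2},\qquad n\ge n_0.
\end{equation}

Choose $C\varrho_n^{-d-1}$ such cylinders so that any two points of $Q$ at distance at most $\varrho_n/4$ lie in one of them, and let $O_n^*$ be the largest of their oscillations. By \eqref{osc},
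\[
\E\sum_{n\ge n_0}\bigl(\varrho_n^{-N/p}O_n^*\bigr)^p\le C\sum_{n\ge n_0}\varrho_n<\infty.
\]
In particular $O_n^*\to0$, so the spatial averages of $u$ over shrinking balls converge uniformly on $Q$ to a continuous version. As the $\varrho_n$ decrease geometrically, $[u]_{N/p,Q}\le C(1+\sup_{n\ge n_0}\varrho_n^{-N/p}O_n^*)$. This concludes the proof.
\end{proof}

We now apply the theorem to \eqref{spme} on the torus $\TT^d$. In \cite{DGG19} its entropy solution is constructed as a limit of solutions to nondegenerate equations. For a bounded initial value these approximations are of the following kind.

\begin{ass}\label{assapprox}
The processes $u_n\in C_tL^2_x\cap L^2_tH^1_x$ solve $du_n=\dv(b_n(u_n)\nabla u_n)\,dt+\Sigma_n(x,u_n)\cdot dW$ on $[0,T]\times\TT^d$ and converge to $u$ in $L^1(\Omega\times[0,T]\times\TT^d)$. Each $b_n$ is bounded and positive. There are $C_1\ge1$ and $\delta_n\in(0,1]$ such that $|u_n(0)|\le C_1$, $|\Sigma_n(x,v)|\le C_1(1+|v|)$, $b_n(v)\ge C_1^{-1}$ for $|v|\ge1$, and $C_1^{-1}\le b_n(v)/a_{\delta_n}(v)^2\le C_1$ for $|v|\le n$.
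\end{ass}

\begin{cor}\label{cormult}
Under Assumption \ref{assapprox} there is $\beta=\beta(d,m,C_1)>0$ such that, almost surely, $u$ is $\beta$-H\"older continuous on $[t_*,T]\times\TT^d$ for every $t_*>0$.
\end{cor}
\begin{proof}
Let $n\ge M\ge C_1$ and stop $u_n$ at the first violation of $|u_n|\le M$. Up to this time $u_n\in\cS(a_{\delta_n},C_1(1+M))$, with $\nu=C_1^{-1}$ and $\Lambda=C_1$. Theorem \ref{main} and Lemma \ref{bdd} show that the seminorms $[u_n]_{\beta,[t_*,T]\times\TT^d}$ are bounded in probability as $n\to\infty$, for some $\beta$ independent of $M$. The seminorm is lower semicontinuous under convergence almost everywhere, so Fatou's lemma along a subsequence gives the claim.
\end{proof}

For the Burgers flux we obtain a complete description, which is summarized in Table \ref{tab}.

\begin{cor}\label{corburgers}
The solution of \eqref{burgers} is almost surely locally H\"older continuous on $(0,\infty)\times\TT$ if and only if $m\le3$. In this case it satisfies the moment bounds of Theorem \ref{main} on $[t_*,T]\times\TT$. For $m=3$ there is no H\"older exponent for which the seminorm on $[\frac12,1]\times\TT$ has moments of all orders.
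\end{cor}
\begin{proof}
Let $m\le3$. Equation \eqref{viscous} has the form \eqref{eq} with $a=a_\delta$, $A=(b+\frac12u^2)D/a^2$, $G=uD/a$ and $f=0$. We have $2^{1-m}\le b/a^2\le m+1$, and $u^2\le a^2$ because $|u|\le1$ and $m\le3$. Since $A\cdot D-\frac12G^2=b|D|^2/a^2$, condition \eqref{struct} holds with constants independent of $\delta$. We conclude by Theorem \ref{main} and Fatou's lemma. The other assertions are Propositions \ref{super} and \ref{crit}.
\end{proof}

\begin{table}[h!]
\centering
\begin{tabular}{lll}\toprule
&\textbf{Noise relative to }$|u|^\kappa|\partial_xu|$&\textbf{Solution of \eqref{burgers}}\\\midrule
$1<m<3$&subcritical&H\"older continuous\\
$m=3$&critical&H\"older continuous, no exponent has all moments\\
$m>3$&supercritical&not H\"older continuous of any order at $(\tau_*,0)$\\\bottomrule
\end{tabular}
\caption{Regularity under the noise $u\,\partial_xu\circ dW$}\label{tab}
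\end{table}

\begin{rmk}
Proposition \ref{crit} shows that the H\"older exponent in Theorem \ref{main} must tend to zero as $p\to\infty$. We have not determined its optimal value. Our estimates are interior ones and do not cover the fast diffusion range $m<1$. For $m>3$ we also leave open whether the solution of \eqref{burgers} has some weaker modulus of continuity.
\end{rmk}

\appendix
\section{Boundedness under Multiplicative Noise}
Supremum estimates which are uniform in the viscosity are due to \cite{DG19}. We include the simple version on the torus that was used above.

\begin{lem}\label{bdd}
Under Assumption \ref{assapprox}, for every $\eps>0$ there is $M$ such that, for all $n$, we have $|u_n|\le M$ on $[0,T]\times\TT^d$ with probability at least $1-\eps$.
\end{lem}
\begin{proof}
We drop the index $n$. Let $p:=3(d+3)$ and $Y_t:=\int(1+u_t^2)^{p/2}\,dx$. It\^o's formula, applied first with a truncated second derivative, shows that $e^{-Ct}Y_t$ is a supermartingale. Hence there is $R$ such that $\tau:=T\wedge\inf\{t\,|\,Y_t>R\}$ equals $T$ with probability at least $1-\eps/3$.

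For $M\ge C_1+2$ put $k_i:=M-2^{-i}$, and let $V_i(t)$ be the measure of $\{u>k_i\}\cap([0,t]\times\TT^d)$. Then $V_0(\tau)\le RT(M-1)^{-p}$. With $\theta:=1-3/p$, It\^o's formula and H\"older's inequality give, for $t\le\tau$,
\[
\int(u_t-k_i)_+^3\,dx+\frac{6}{C_1}\int_0^t\!\!\int(u-k_i)_+|\nabla u|^2\,dx\,ds\le CV_i(t)^\theta+\mathcal M_t,
\]
where $\mathcal M$ is a local martingale and $C$ depends on $R$ and $T$. This is \eqref{energy} without cutoff functions and with $V_i^\theta$ in place of $V_i$. The proof of Lemma \ref{DG} shows that, outside an event of probability $\eps2^{-i-1}/3$,
\[
V_i(\tau)\le\vartheta_i\le1\quad\text{implies}\quad V_{i+1}(\tau)\le\bigl(C_*^{i+1}\vartheta_i^\theta/\eps\bigr)^{1+2/d}.
\]
We have $\chi:=\theta(1+2/d)-1>0$. For small $\vartheta_0$ the sequence $\vartheta_i:=\vartheta_0C_*^{-i(1+2/d)/\chi}$ therefore makes the right side at most $\vartheta_{i+1}$. Choosing $M$ so large that $V_0(\tau)\le\vartheta_0$, we get $u\le M$ on $[0,\tau]\times\TT^d$ outside an event of probability $\eps/3$. The same argument applies to $-u$.
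\end{proof}

\end{document}
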